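# Word maps on simple groups: surjectivity on PSL₂ and almost surjectivity in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nontrivial word map is surjective on PSL₂(ℂ), and we determine all possible images of word maps on SL₂(ℂ). We then prove that a word which is not a proper power takes as a value every element of an alternating, special linear or finite classical group of degree n that has at most εn cycles, or eigenspaces of dimension at most εn. Here ε > 0 depends only on the word. Consequently such a word takes almost every value in finite simple groups of large rank.

## 1. Introduction

Let F_d be the free group on x₁,…,x_d. For w ∈ F_d and a group G, let w(G) be the set of values of w in G. We write [x,y] = xyx⁻¹y⁻¹, and call w a *non-power* if w ≠ 1 and w is not a proper power.

Bandman, Grunewald and Kunyavskiĭ [BGK] studied word equations in SL₂ through the trace map. The basic question of the subject is which elements of a simple group are values of a given word. Borel [B] proved that nontrivial word maps on semisimple algebraic groups are dominant. We address two problems that go beyond dominance.

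### Rank one

It has been conjectured that every nontrivial word is surjective on PSL₂(ℂ); see [KMRY, Conjecture 1.7] and [GKP, Question 2.1]. Bandman and Zarhin [BZ] showed that all semisimple elements are values, and proved the conjecture for words outside the second derived subgroup. Inside that subgroup only special families were known, such as the words [[xᵃ,yᵇ],[xᶜ,yᵈ]] of [JS].

**Theorem A.** *Let w ≠ 1, and let K be an algebraically closed field whose characteristic is zero or exceeds the length of w. Then w(PSL₂(K)) = PSL₂(K).*

Let 𝒰 be the class of nontrivial unipotent elements of SL₂(ℂ).

**Theorem B.**

1. *As w ranges over the nontrivial words, the complement of w(SL₂(ℂ)) takes exactly the five values* ∅, −𝒰, {−1}, 𝒰, 𝒰 ∪ {−1}. *The last three occur for non-powers.*
2. *The non-power [x, yx²y⁻¹] is surjective neither on SLₙ(ℂ) nor on SU(n), for every even n.*

Part 2 disproves, for SU(n), Larsen's conjecture that every nontrivial word is surjective on compact simple Lie groups of large rank (see [ST] and [GKP, §2.1]). The omitted element is central, so the conjecture for adjoint groups is unaffected.

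### Large rank

Shalev conjectured that a non-power is surjective on all large finite simple groups S. This fails for PSL₂(q) [JLO], but is still expected for alternating groups and in large rank (see [ST]). The following was known for an arbitrary w ≠ 1 and large S.

- Larsen [L] proved |w(S)| ≥ |S|^{1−ε}.
- Larsen and Shalev [LS] proved |w(Aₙ)| ≥ n^{−C}|Aₙ| with an absolute C > 1. They also proved |w(S)| ≥ c|S|/r in Lie rank r, outside the linear and unitary families.
- Larsen, Shalev and Tiep [LST] proved w(S)² = S.
- Schneider and Thom [ST] proved that word images in large symmetric and classical groups are dense for the normalized Hamming and rank metrics.

None of these gives a positive proportion of values as the rank grows. We obtain proportion tending to 1, from an explicit criterion.

A *space* V of dimension n will mean an object of one of three kinds.

| Kind | V | Aut(V) | G(V) |
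|---|---|---|---|
| (S) | a set of n points | Sₙ | Aₙ |
| (L) | a vector space over any field K | GLₙ(K) | SLₙ(K) |
| (F) | a symplectic, hermitian or quadratic space over a finite field K | the isometry group | Sp, SU or Ω |

Forms are nondegenerate; for a quadratic form we mean that its polar form is nondegenerate. For g ∈ Aut(V), let ν(g) be the number of cycles of g in case (S), counting fixed points. Otherwise let ν(g) be the largest dimension of an eigenspace of g over the algebraic closure, which is also the number of invariant factors of g.

**Theorem C.** *For every non-power w there is a constant c, depending only on w, with the following property. If V is any space of dimension n, then every g ∈ G(V) with ν(g) ≤ n/c lies in w(G(V)).*

**Theorem D.** *Let w = vᵏ, where v is a non-power and k ≥ 1. There are δ > 0 and r₀ with the following property. If S is alternating of degree at least r₀, or finite simple of Lie type and rank at least r₀, then w(S) contains all but at most |S|^{1−δ} of the k-th powers in S.*

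*In particular, if w is a non-power, then |w(S)|/|S| → 1 as the degree or rank tends to infinity, uniformly in the field.*

**Corollary E.** *Let w ≠ 1, and let n be large in terms of w.*

1. *The set w(Aₙ) contains a cycle of length n − O_w(1), and |w(Aₙ)| ≥ |Aₙ|/n.*
2. *The set w(PGLₙ(ℂ)) contains every regular element.*

Part 1 answers two questions of Larsen and Shalev (in Problems 1.4 and 1.10 of the arXiv version of [LS]). We do not prove full surjectivity in large rank: elements with ν(g) > n/c remain untreated.

**Sources of ideas.** Theorem A uses the root count behind the Mason–Stothers theorem. Theorem B uses the classical involution that inverts both generators of an irreducible two-generator subgroup of SL₂(ℂ). Theorem C combines Stallings graphs, the absorption idea from extremal combinatorics, and a linear analogue of Rokhlin's tower lemma. Its main new ingredient is a configuration of five edges, called a port, which inserts an arbitrary commutator at a single occurrence of a letter of w.

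## 2. Rank one

### Proof of Theorem A

We may assume that w has length at least 2, so char K ≠ 2. By Borel's theorem, tr w is nonconstant on SL₂(K)^d.

Any two d-tuples are joined by finitely many moves, each multiplying one entry by 1 + tE₁₂ or 1 + tE₂₁. So tr w is nonconstant along one such line. The values of w on that line form a matrix W(t) ∈ SL₂(K[t]). Its trace P(t) has degree D, where D is at least 1 and at most the length of w. Hence P′ has degree exactly D − 1.

Since P takes every value in K, the image of w contains every conjugacy class of trace different from ±2. It also contains 1. It remains to find a noncentral value of trace ±2.

Suppose there is none. Then W(t₀) = ±1 at every root t₀ of P² − 4. Differentiating det W = 1 gives tr(W⁻¹W′) = 0, so P′(t₀) = 0. Thus t₀ has multiplicity μ ≥ 2 in P² − 4, and multiplicity at least μ − 1 ≥ μ/2 in P′. The multiplicities μ sum to 2D. Hence deg P′ ≥ D, a contradiction. ∎

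### Proof of Theorem B

Nontrivial commutators in a free group are non-powers [Sc]. So all the commutator words below are non-powers.

*Part 2.* Put Y = yx²y⁻¹ and suppose that [x,Y] = ζ·1, where ζ is a primitive n-th root of unity. The spectra of x and Y are both invariant under multiplication by ζ. Hence Y has n distinct eigenvalues. Since n is even, the spectrum of x is invariant under −1, so x² has a repeated eigenvalue. This contradicts the conjugacy of Y and x².

*Part 1.* By the preceding proof, the complement of the image is a union of some of the classes 𝒰, −𝒰 and {−1}. It cannot contain both 𝒰 and −𝒰. It cannot contain both −𝒰 and −1, because the trace −2 is attained. This leaves the five listed sets.

The words x and x² give ∅ and −𝒰. The word of part 2 omits −1. It attains 𝒰 at x = diag(2,1/2), y = 1 + E₁₂. So it gives {−1}.

Let σ be the automorphism of F₂ inverting x and y. Call P a *palindrome* if σ(P) = P⁻¹.

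**Claim.** *If P and Q are palindromes in [F₂,F₂], then [P,Q] omits 𝒰.*

If the matrices x and y have a common eigenvector, then P and Q are simultaneously unitriangular, so [P,Q] = 1. Otherwise j = xy − yx is invertible, since det j = 2 − tr[x,y] ≠ 0. Rescale j to have determinant 1. From tr j = tr(jx) = tr(jy) = 0 we obtain

j² = −1, jxj⁻¹ = x⁻¹, jyj⁻¹ = y⁻¹.

Therefore [P,Q] = PQ·σ(PQ) = −(PQj)². No element of −𝒰 is a square in SL₂(ℂ), which proves the claim.

Let H ⊂ SL₂(ℂ) be the binary icosahedral group. Lift three involutions generating A₅ to j₁, j, j₂ ∈ H. The elements x = j₁j and y = jj₂ generate H, and j inverts both. Choose a quaternion subgroup {±1,±i,±j,±k} of H.

The group H is perfect, and its elements of order 4 are all conjugate. So there are u, v ∈ [F₂,F₂] whose values conjugate j to i and to k, respectively. The palindromes P = uσ(u)⁻¹ and Q = vσ(v)⁻¹ then take the anticommuting values ij⁻¹ and kj⁻¹. Thus [P,Q] attains −1, and the complement of its image is exactly 𝒰.

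Finally, R = QP²Q⁻²P²Q is a palindrome in [F₂,F₂]. Also [P,R] ≠ 1, since P and Q freely generate a free group. If [P,R] took the value −1, then P would have trace zero. This would give P² = −1 and R = 1, which is absurd. So [P,R] gives 𝒰 ∪ {−1}. ∎

## 3. Graphs with ports

From now on maps act on the right. In §§3–6 we fix a non-power w. After conjugating w and renaming or inverting generators, we may assume that w = s₁⋯s_ℓ is cyclically reduced and that s_ℓ = x, where x = x₁. Indices are taken modulo ℓ. Put

I = {i : sᵢ = x^{±1}}.

### Strands

A *graph* is a set of vertices with partial injections x₁,…,x_d. We draw an x_j-edge from v to vx_j. For a letter s = x_j^{±1}, a *slot of type s* is a pair (v,s) with vs undefined. A finite graph has equally many slots of types s and s⁻¹.

A *state* is a pair (v,i), where v is a vertex and i ∈ ℤ/ℓ. Whenever vsᵢ is defined, there is a *step of phase i*

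(v,i−1) → (vsᵢ,i).

Each state has at most one incoming and one outgoing step. The connected components of this system are called *strands*. They trace reduced paths reading w periodically. A strand is *closed* if it is a cycle.

A strand with last state (v,i) has an *end* at the slot (v,s_{i+1}). A strand with first state (v,i) has an end at (v,sᵢ⁻¹). At most ℓ ends lie at any slot.

The 2ℓ cyclic shifts of w and w⁻¹ are distinct, because w is a non-power and is not conjugate to its inverse. This gives:

**(★)** *Two sequences of ℓ consecutive steps that run along the same edge path, in the same or opposite directions, coincide.*

### Ports

For each x-edge e and each i ∈ I, exactly one step of phase i crosses e. Call it the *passage* (e,i).

A *port* is a tuple (e₀,…,e₄) of x-edges. For each i ∈ I it has a list Λᵢ of passages:

- Λᵢ = (e₀,i), (e₁,i), (e₂,i), (e₃,i), (e₄,i), if sᵢ = x and i ≠ ℓ;
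- Λᵢ = (e₄,i), (e₃,i), (e₂,i), (e₁,i), (e₀,i), if sᵢ = x⁻¹;
- Λ_ℓ = (e₁,ℓ), (e₃,ℓ), (e₂,ℓ), (e₄,ℓ).

The one remaining passage, (e₀,ℓ), is called *active*. A strand is *active* if it contains an active passage.

A *marked graph with spacing T* is a finite graph with a family of ports. The edges of the ports, called *marked edges*, must all be distinct, and the following must hold.

**(P)** *The passages in each list occur in the listed order along a strand. Each occurs exactly T steps after the previous one, with no crossing of a marked edge in between.*

Put M = ℓ² + ℓ.

**Lemma 1.** *For some T there is a marked graph Δ with spacing T such that:*

(a) *Δ has exactly one closed strand, which is active and has length ℓ;*

(b) *no strand has both ends at the same slot;*

(c) *there are M "reserved" slots of each type, and every strand with an end at a reserved slot is active.*

*Proof.* We use three kinds of pieces, each with a finite *core*.

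- The Cayley tree of F_d, with one x-edge as core.
- The Schreier graph of ⟨w⟩. It is a circuit labelled w with trees attached, and the circuit is its core.
- A *half-tree of type s*: the component of 1 in the Cayley tree after deleting the edge from 1 to s. Its core is the vertex 1, and its only slot is (1,s).

Take M half-trees of each type and reserve their slots. Let k be the total number of strand ends at these slots.

Next take k + 1 ports. In one exceptional port, let e₀ be the last edge of the circuit in a copy of the Schreier graph. Let every other marked edge be the core of its own Cayley tree. All pieces are disjoint.

Call a strand *special* if it crosses a marked edge or ends at a slot. One special strand goes around the circuit, and its only marked passage is the active passage of the exceptional port. By (★), no other strand follows the circuit for ℓ consecutive steps. So every other special strand crosses a marked edge at most once. It leaves the core along two infinite rays, or along one ray in a half-tree.

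By (★), any two of these finitely many rays have finite overlap. Cut each ray at a vertex that is outside the core and on no other ray. Keep only the cores and the truncated rays. Each ray now ends at its own leaf.

We can *splice* an outgoing ray to an incoming ray by attaching a new path between their leaves. We label it by a subword of www⋯ with the appropriate initial and final phases. The result is still a graph, since w is cyclically reduced. We always give the new path length at least 2ℓ, and we may lengthen it by any multiple of ℓ.

For each list, splice together the strands of its passages in the listed order. Choose the lengths so that (P) holds with one common multiple T of ℓ. Then splice each of the k special strands in the half-trees to the strand through the active passage of a different nonexceptional port. This defines Δ and gives (c). Apart from the circuit strand, each resulting special strand has its two ends at different vertices.

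Now consider any strand of Δ that is closed or has both ends at the same slot. It has positive length, because sᵢ⁻¹ ≠ s_{i+1}. So it traces a reduced path returning to its starting vertex, and some subpath goes once around an embedded circuit.

If that circuit is the original one, then (★) shows that our strand is the circuit strand. Otherwise the circuit contains a whole splicing path. Our strand then follows at least ℓ consecutive edges of that path. By (★) it is one of the spliced strands, which is impossible. This proves (a) and (b). ∎

**Proposition 2.** *For every m ≥ |Δ| there is a marked graph with m vertices and spacing T in which every x_j is an even permutation, every strand is active, and some strand has length ℓ.*

*Proof.* Add isolated vertices to Δ until there are m vertices. Properties (a) and (b) persist. We now add unmarked edges, which does not affect (P).

Call two slots *adjacent* if they are the two ends of a strand. Each slot has at most ℓ neighbours, so at most M other slots lie within distance 2 of it.

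Suppose there are more than M unreserved slots of type x_j⁻¹. Choose an unreserved slot α of type x_j. Then choose an unreserved slot β of type x_j⁻¹ at distance greater than 2 from α, and join α to β by an edge.

By (b) and the choice of β, each new strand consists of exactly two old strands. Its ends are a neighbour of α and a neighbour of β, and these are distinct. So (a) and (b) persist. Repeat until at most M unreserved slots of each type remain.

In a final stage, join each remaining unreserved slot to a reserved slot of the opposite type, and pair off the remaining reserved slots. Each x_j is now a permutation. If it is odd, exchange the targets of two x_j-edges issuing from reserved slots.

Every edge added in the final stage uses a reserved slot. A strand crossing such an edge contains a strand of Δ with an end at that slot, and is therefore active. A strand crossing no such edge was closed before the final stage, so it is the active strand in (a). ∎

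## 4. Inserting a commutator

We write ⊕ for disjoint union in case (S), direct sum in case (L), and orthogonal sum in case (F). We use two standard facts.

**(G1)** G(V) is the kernel of a homomorphism χ from Aut(V) to an abelian group, and χ is multiplicative over ⊕. It is the sign, the determinant, the determinant together with the spinor norm, or the Dickson invariant.

**(G2)** If dim V exceeds an absolute constant, then every element of G(V) is a commutator of two elements of Aut(V). This is due to Ore [O] in case (S), Thompson [T] in case (L), and Liebeck, O'Brien, Shalev and Tiep [LOST] in case (F).

Fix a multiple m of 4 with m ≥ |Δ|. Let Γ₁ and Γ₂ be graphs from Proposition 2 with m and m + 1 vertices. Let Γ be their disjoint union, and let π be the permutation w(x₁,…,x_d) of Γ.

Let B be the set of terminal vertices of the edges e₀, one for each port. Since every strand is active, B meets every cycle of π. For b ∈ B, let h_b be the least h ≥ 1 with bπʰ ∈ B. Then Γ is partitioned into the *towers*

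{b, bπ, …, bπ^{h_b−1}}, b ∈ B.

The strand of length ℓ in Γ₁ gives a point b₀ ∈ B ∩ Γ₁ with h_{b₀} = 1. All these data depend only on w.

Let W and W′ be spaces of the same type. Attach a copy W_v of W to each v ∈ Γ₁, and a copy W_v of W′ to each v ∈ Γ₂. Put

V = ⊕_{v∈Γ} W_v, U = ⊕_{b∈B} W_b.

The x_j and π act on V by permuting the copies. They lie in G(V), since an even permutation is a product of commutators. Extend automorphisms of U by the identity on the other summands.

**Proposition 3.** *If C is a commutator in Aut(U), then πC ∈ w(G(V)).*

*Proof.* Write C = αβα⁻¹β⁻¹, and put

(γ₀,γ₁,γ₂,γ₃,γ₄) = (C, β, α, β⁻¹, α⁻¹).

Then

γ₀γ₁γ₂γ₃γ₄ = 1, γ₄⁻¹γ₃⁻¹γ₂⁻¹γ₁⁻¹γ₀⁻¹ = 1, γ₁γ₃γ₂γ₄ = 1.  (1)

For each k, the sum of the W_v over the terminal vertices of the edges e_k is a copy of U, indexed by the ports. These five copies involve disjoint sets of vertices. Let D act as γ_k on the k-th copy and trivially on the other summands. By (G1), X = xD lies in G(V). We show that w(X,x₂,…,x_d) is conjugate to πC in Aut(V). This suffices, because G(V) is normal in Aut(V).

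Take copies Vᵢ of V for i ∈ ℤ/ℓ, and index their summands by the states (v,i). Let Sᵢ: V_{i−1} → Vᵢ be the letter sᵢ evaluated at (X,x₂,…,x_d). Along a step crossing an unmarked edge, Sᵢ is the identity map between the two summands. Along the passages (e_k,i), taken together over all ports, it is γ_k if sᵢ = x, and γ_k⁻¹ if sᵢ = x⁻¹.

For each port and each i ∈ I, consider the strand segment from the first through the last passage of Λᵢ. By (P), its only marked passages are those in that list. Hence these segments have no steps in common, and none repeats a step.

For fixed i, the segments in the different ports have the same length and the same phases. Summing corresponding states over all ports therefore gives a chain of maps

U → U → ⋯ → U.

Call these maps φ₁,…,φ_r. By (1), φ₁⋯φ_r = 1.

Change coordinates on the t-th interior copy of U by φ₁⋯φ_t. Every map in the chain becomes the identity. No other map changes, because both steps at an interior state belong to its segment. Do this for every i ∈ I. The only nontrivial map left is C, along the active passages.

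We have thus found Aᵢ ∈ Aut(Vᵢ), with A_ℓ = A₀, such that

A_{i−1}SᵢAᵢ⁻¹ = sᵢ for 1 ≤ i < ℓ, and A_{ℓ−1}S_ℓA₀⁻¹ = xC.

Multiplying gives A₀ w(X,x₂,…,x_d) A₀⁻¹ = πC. ∎

## 5. Towers for an element with small ν

We must show that every g with small ν(g) is conjugate to some πC. The first step is to approximate g by a long cycle.

In case (L), rational canonical form writes g as a sum of ν(g) companion matrices. Hence there is a cyclic permutation g₀ of a basis with

rank(g − g₀) ≤ ν(g).  (2)

Here is the analogue for forms. "Totally singular" means totally isotropic in the symplectic and hermitian cases.

**Lemma 4.** *In case (F), for every g ∈ Aut(V) there is an isometry g₀ that cyclically permutes N ≥ n/2 − 1 mutually orthogonal hyperbolic planes and satisfies rank(g − g₀) = O(ν(g)). The implied constant is absolute.*

*Proof.* A perturbation of rank ρ changes ν by at most ρ. So we may conjugate g, and we may multiply it a bounded number of times by isometries t with rank(t − 1) = O(ν(g)).

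*Step 1: reduction to a hyperbolic space.* Write V as the sum of a hyperbolic space and a space V₀ of dimension at most 2. The subspace V₀ + V₀g lies in a nondegenerate subspace of dimension at most 8. By Witt's theorem in that subspace, we can modify g to fix V₀ pointwise. So we may assume that V is hyperbolic of dimension 2N.

*Step 2: an invariant totally singular subspace of dimension N.* Let L₀ be a maximal g-invariant totally singular subspace, and let dim(L₀^⊥/L₀) = 2k.

Suppose k ≥ 2. We claim that L₀^⊥/L₀ contains a nonzero singular vector u with (u,ugⁱ) = 0 for 1 ≤ i ≤ k − 2. These conditions are at most k − 1 homogeneous quadratic equations in 2k variables. In the hermitian case they are at most 2(k − 1) such equations in 4k variables over the fixed subfield. The Chevalley–Warning theorem gives the claim.

The vectors u, ug, …, ug^{k−2} span a totally singular subspace. They are independent, since otherwise their span would be g-invariant, contradicting the maximality of L₀. Let L₁ be the preimage of their span. If k ≤ 1, put L₁ = L₀. In both cases dim(L₁ ∩ L₁g) ≥ N − 2.

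Extend L₁ to a totally singular subspace L of dimension N, and put J = L ∩ Lg. Then J^⊥ = J + V₁, where V₁ is a nondegenerate complement to J of dimension at most 4. We have

L = J + (L ∩ V₁), Lg = J + (Lg ∩ V₁).

By Witt's theorem, an isometry of V₁ takes Lg ∩ V₁ to L ∩ V₁. Extended by the identity on V₁^⊥, it takes Lg to L. So we may assume Lg = L.

*Step 3: reduction to a shift.* Choose a totally singular complement L′ to L. Each t ∈ GL(L) extends to an isometry preserving L′, and this doubles rank(t − 1). Since ν(g|_L) ≤ ν(g), by (2) we may assume that g cyclically shifts a basis e₁,…,e_N of L. Let f₁,…,f_N be the dual basis of L′, and let g₀ shift both bases.

The isometries fixing L pointwise are the maps

u(a): eᵢ ↦ eᵢ, fᵢ ↦ fᵢ + Σ_j a_{ij}e_j.

Here a ranges over the additive group 𝒜 of symmetric, skew-hermitian or alternating matrices, according to the form. Thus g = g₀u(a) for some a ∈ 𝒜. For b ∈ 𝒜 we have

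u(b) g u(b)⁻¹ = g₀ u(b⁺ + a − b),

where b⁺_{i+1,j+1} = b_{ij}, with indices modulo N.

Let b be zero in its first row and column, and put b_{ij} = b_{i−1,j−1} + a_{ij} for 2 ≤ i,j ≤ N. Then b ∈ 𝒜, and b⁺ + a − b vanishes outside the first row and column. Its rank is at most 2, which finishes the proof. ∎

**Lemma 5.** *Given positive integers h₁,…,h_k, there is a constant c′ with the following property. Let V be any space of dimension n, and let g ∈ Aut(V). Let W₁,…,W_k be spaces of the same type as V, with*

Σ_j h_j dim W_j ≤ n − c′ν(g).

*Then there is a decomposition*

V = U₀ ⊕ ⊕_{j=1}^{k} ⊕_{i=0}^{h_j−1} U_j gⁱ, *with U_j ≅ W_j for j ≥ 1,*

*such that g maps U₀ ⊕ ⊕_j U_j g^{h_j−1} onto U₀ ⊕ ⊕_j U_j.*

*Proof.* Call the U_j gⁱ with j ≥ 1 the *levels*. A level is a *bottom* if i = 0, and a *top* if i = h_j − 1. The map g takes the sum of the non-top levels onto the sum of the non-bottom levels. In cases (S) and (F), the last assertion therefore follows from the decomposition by taking complements.

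*Case (S).* Go along the cycles of g, cutting off |W_j| consecutive runs of length h_j for each j. Move to the next cycle whenever the next run does not fit. This wastes fewer than max h_j points per cycle. Let U_j consist of the first points of the runs for j, and let U₀ consist of all unused points.

*Case (F).* Take g₀ from Lemma 4, and put ρ = rank(g − g₀). Cut its cycle of planes into disjoint runs, using runs of length h_j for the index j. Let Y_j be the sum of the first planes of the runs for j. If c′ is large enough, we can arrange that

dim Y_j ≥ dim W_j + 2h_jρ + 2.

The spaces Y_j g₀ⁱ, for 0 ≤ i < h_j, are mutually orthogonal. Put

Y′_j = {y ∈ Y_j : yg₀ⁱ ∈ ker(g − g₀) for 0 ≤ i < h_j}.

This subspace has codimension at most h_jρ in Y_j, and gⁱ = g₀ⁱ on it for 0 ≤ i < h_j. It contains a nondegenerate subspace of dimension at least dim Y_j − 2h_jρ ≥ dim W_j + 2. By the classification of forms over finite fields, that subspace contains a copy U_j of W_j. Let U₀ be the orthogonal complement of all the levels.

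*Case (L).* Take g₀ from (2) and cut its cycle of basis vectors in the same way, obtaining Y_j and Y′_j. Let Z_j ⊂ V* be spanned by the corresponding dual basis vectors.

The contragredient actions of g and g₀ also differ in rank ρ. So there is a subspace Z′_j ⊂ Z_j, of codimension at most h_jρ, on which gⁱ = g₀ⁱ for 0 ≤ i < h_j. The pairing of Y′_j with Z′_j has rank at least dim W_j. Choose U_j ⊂ Y′_j and Φ_j ⊂ Z′_j of that dimension and in perfect duality.

The level U_j gⁱ pairs perfectly with the dual level Φ_j gⁱ, and trivially with every other dual level. Let U₀ be the annihilator of all the dual levels. This gives the direct sum decomposition.

The sum of U₀ and the tops is the annihilator of the non-top dual levels. So g maps it onto the annihilator of the non-bottom dual levels, which is the sum of U₀ and the bottoms. ∎

## 6. Proof of Theorem C

Keep m, Γ, B and b₀ from §4. Let g ∈ G(V) satisfy ν(g) ≤ n/c, where c will be large in terms of w. In particular n ≥ c.

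Since m + 1 is coprime to 2m, we can write

n = ma + (m+1)a′, with a even and 2 ≤ a′ ≤ 2m + 1.

Note that a′ ≡ n (mod 2). Choose spaces W and W′ of dimensions a and a′ such that

V ≅ W^{⊕m} ⊕ (W′)^{⊕(m+1)}.

Only case (F) needs comment. There we take W hyperbolic and W′ Witt equivalent to V. This works because 4 divides m, and the Witt groups concerned have exponent dividing 4. We may now identify V with the space ⊕ W_v of §4.

Let c′ be the constant of Lemma 5 for the heights h_b with b ≠ b₀. We have

Σ_{b≠b₀} h_b dim W_b = n − a.

Also a = n/m − O(m), so a ≥ c′ν(g) if c is large enough. Lemma 5 gives spaces U_b ≅ W_b for b ≠ b₀, and a remainder which we call U_{b₀}. By counting dimensions, and by Witt cancellation in case (F), U_{b₀} ≅ W = W_{b₀}.

Choose isomorphisms θ_b: W_b → U_b. Define θ ∈ Aut(V) by

(yπⁱ)θ = (yθ_b)gⁱ for y ∈ W_b and 0 ≤ i < h_b.

Then g′ = θgθ⁻¹ agrees with π on every summand that is not at the top of its tower. Both g′ and π map the sum of the top summands onto U. Hence C = π⁻¹g′ preserves U and is the identity on each W_v with v ∉ B.

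Since χ(g′) = χ(π) = 1, we have C ∈ G(U). As dim U ≥ a is large, (G2) shows that C is a commutator in Aut(U). By Proposition 3, g′ = πC lies in w(G(V)). So does its conjugate g. ∎

## 7. Counting the exceptions

**Lemma 6.** *For each c there is η > 0 such that, for finite V of sufficiently large dimension n, the proportion of g ∈ Aut(V) with ν(g) > n/c is at most |Aut(V)|^{−η}.*

*Proof.* In Sₙ, the mean of n^{ν(g)} is n(n+1)⋯(2n−1)/n! < 4ⁿ. So the proportion is at most 4ⁿn^{−n/c}, which suffices.

Now let V be a vector space over a field K with q elements. We first show that every linearly independent D-tuple (yᵢ) has an Aut(V)-orbit of size at least

q^{nD−4D²}.  (3)

This is clear in case (L). In case (F), place the tuple in a nondegenerate subspace V₁ of dimension at most 2D. By Witt's theorem, the orbit contains (yᵢ + zᵢ) whenever the vectors zᵢ ∈ V₁^⊥ span a totally singular subspace. That condition consists of at most D² homogeneous quadratic equations over K, or over its fixed subfield in the hermitian case. Warning's second theorem gives at least q^{(n−2D)D−2D²} solutions, proving (3).

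Put t = ⌈n/c⌉. If ν(g) ≥ t, there is a monic irreducible f ∈ K[z], of degree e ≤ c, with dim ker f(g) ≥ et. Fix f, and put j = ⌊t/(8e)⌋ and D = ej.

For such g, at least q^{(t−1)D} tuples (v₁,…,v_j) in ker f(g) are independent over K[z]/(f). Each gives a K-independent D-tuple (v_r gⁱ), with 0 ≤ i < e. On the span of this tuple, g acts by a fixed matrix depending only on f and j.

There are at most q^{nD} independent D-tuples. By (3), a random g acts on a given one in the prescribed way with probability at most q^{4D²−nD}. By Markov's inequality, the proportion of g with dim ker f(g) ≥ et is at most

q^{4D²−(t−1)D} ≤ q^{−D(t/2−1)}.

Here D ≥ t/8 − c. There are at most q^{c+1} choices of f, and |Aut(V)| ≤ q^{n²}. The lemma follows. ∎

**Proof of Theorem D.** For large r₀, the group S is G(V) modulo its centre, for some finite space V of large dimension. Odd-dimensional orthogonal groups in characteristic 2 are covered, since they are isomorphic to symplectic groups. Moreover log|S| / log|Aut(V)| → 1 as n → ∞, uniformly in the field.

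Theorem C and Lemma 6 now give |S ∖ v(S)| ≤ |S|^{1−δ}. A k-th power outside w(S) is the k-th power of an element outside v(S), so there are at most |S|^{1−δ} of them. ∎

**Proof of Corollary E.** Write w = vᵏ with v a non-power.

*Part 1.* Choose r ≡ 1 (mod 2k) with n − 2k < r ≤ n. An r-cycle is even and has ν ≤ 2k. So it is a value of v, by Theorem C. Its k-th power is again an r-cycle.

Let n′ be the even member of {n−1, n}. By the Chinese remainder theorem, there is a residue class modulo 2k in which every a has both a and n′ − a coprime to 2k.

For such a with 1 < a < n′/2, consider the permutations whose nontrivial cycles have lengths a and n′ − a. They are k-th powers in Aₙ, and form a proportion 2/(a(n′−a)) of it. Summing over a, the k-th powers form a proportion at least c_k(log n)/n, with c_k > 0. Theorem D gives the claim.

*Part 2.* A regular element is represented by a matrix g ∈ GLₙ(ℂ) with ν(g) = 1. Choose h with hᵏ = g. Then ν(h) = 1. Rescale h to have determinant 1, and apply Theorem C to v. ∎
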